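\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pone}{\mathbb P^1}
\newcommand{\cO}{\mathcal O}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\title[Calabi's problem in every positive genus]
{Complex Structures on \(\Sigma_g\times S^4\):\\
Calabi's Problem in Every Positive Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that \(\Sigma_g\times S^4\) is a complex manifold for every
closed orientable surface \(\Sigma_g\) of genus \(g\ge1\). This settles
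the cases \(g\ge2\) of Calabi's problem. Moreover, every almost complex
structure on these manifolds is homotopic to an integrable one.
\end{abstract}

\maketitle

\section{Introduction}

The product of \(S^4\) with a closed orientable surface \(\Sigma_g\) is
almost complex, and Calabi \cite{Cal} asked in 1958 whether it is complex.
Genus zero is treated by Liang--Liu--Zhang \cite{LLZ} and Guo--Fang--Lu
\cite{GFL}, starting from the recent construction on \(S^6\).
Gao--Tang--Yan \cite{GTY} solved the problem in genus one by compactifying
a family of complex two-tori over \(\C^*\), and they obtained
higher-dimensional products with \(S^4\) in \cite{GTY2}. To our knowledge,
no case with \(g\ge2\) was known. We treat all of them, and we also
prescribe the homotopy class of the structure.

\begin{theorem}\label{thm:main}
For every \(g\ge1\), the manifold \(\Sigma_g\times S^4\) admits a complex
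structure. More precisely:
\begin{enumerate}
\item for every \(k\in\Z\) there is a complex structure which induces the
product orientation and has \(\langle c_1,[\Sigma_g]\rangle=2k\);
\item every almost complex structure on \(\Sigma_g\times S^4\) is
homotopic to an integrable one.
\end{enumerate}
\end{theorem}

The refinement is also new in genus one. None of these structures is
K\"ahler, since all classes of degree two have square zero.

The closest earlier construction is that of Viaclovsky \cite{Via}. He
obtains \(S^6\) from a family of annuli over a K3 surface, closed up by an
automorphism \(G\) for which \(1-G^*\) is invertible over \(\Z\). He then
kills the fundamental group by replacing an elliptic curve with a Hopf
surface, an operation going back to Tsuji \cite{Tsu}. We use this
operation, and an analogue of the condition on \(1-G^*\). We also use the
conifold transitions of Clemens and Friedman \cite{Fri,Fri2} and the
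smoothing theory of Kawamata--Namikawa \cite{KN}. Hashimoto--Sano
\cite{HS} combined the latter with K3 automorphisms of infinite order to
produce non-K\"ahler threefolds. Our building blocks come from deformed
twistor families of K3 surfaces, studied by Greb--Schwald \cite{GS}.

Here is the plan of the proof. A family of K3 surfaces over a conic in the
period domain has an anticanonical divisor consisting of four fibres. We
blow up curves in these fibres and glue copies of the resulting block
according to a four-valent graph drawn on \(\Sigma_g\). At first the normal
bundles have the wrong signs for this. Conifold transitions along sections
destroy the fibrations and some of the blown-up curves, after which an
element of a Weyl group corrects the signs. Further transitions remove the
second homology. The smoothed union has free fundamental group and contains
elliptic curves running around the faces of the graph. Replacing these by
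Hopf surfaces gives a threefold with the fundamental group of \(\Sigma_g\),
with \(\pi_2=0\), and with Euler characteristic \(4-4g\). A theorem of
Kreck--L\"uck identifies it.

The main difficulty is that a conifold transition needs a homological
relation among the contracted curves, and a relation creates a summand
\(S^3\times S^3\). We therefore add small loops to the graph, around which
the volume form has holonomy \(\lambda=2\). The relations are governed by
the factor \(2-\lambda\). It vanishes for the twisted coefficients that
control the deformation, and it is a unit for \(\lambda=1\), the value that
controls the topology once the small loops have been killed.

Section~\ref{sec:surface} constructs the K3 surface along which we glue,
and Section~\ref{sec:family} constructs the family over a conic.
Section~\ref{sec:curves} produces the curves. The blocks are deformed in
Section~\ref{sec:blocks} and glued in Section~\ref{sec:gluing}.
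Section~\ref{sec:topology} determines the topology and proves
Theorem~\ref{thm:main}.

\section{A K3 surface and the reversal of normal bundles}
\label{sec:surface}

This section introduces a K3 surface \(D\) with eighteen rational curves
and two genus-one fibrations. The curves will be centres of blow-ups, and
translations along the fibrations will move them into position. We write
\(\Lambda=U^3\oplus\mathsf E_8^2\) for the K3 lattice. A \emph{root} is a
vector of square \(-2\), and root lattices are negative definite. See
\cite{Huy} for the Torelli theorem and for standard lattice theory.

\subsection{The surface}
Embed \(P=\mathsf E_8\oplus\mathsf D_{10}\) primitively in \(\Lambda\) with
\(P^\perp=\langle2\rangle^2\oplus U\). Let \(\epsilon_1,\epsilon_2,e,f\) be
the standard basis of \(P^\perp\). Let \(d\) be a large power of \(5\), to
be fixed in Proposition~\ref{prop:family}, and write
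\(d=\alpha^2+\beta^2\) with \(\alpha,\beta\) coprime. Put
\[
 x=\alpha\epsilon_1+\beta\epsilon_2,\quad
 y=-\beta\epsilon_1+\alpha\epsilon_2+e,\quad
 h=-\beta\epsilon_1+\alpha\epsilon_2-2df,\quad a_0=h+e.
\]
These vectors are orthogonal, with squares \(2d,2d,2d,-2d\). The lattice
\(T=\langle x,y\rangle\) is primitive, and
\(T^\perp\cap P^\perp=\langle h,a_0\rangle\). Let \(D\) be the K3 surface
with period \(\omega=x+iy\). Its N\'eron--Severi lattice is \(T^\perp\).

\begin{lemma}\label{lem:surface}
For large \(d\), the marking of \(D\) can be chosen with the following
properties.
\begin{enumerate}
\item The eighteen simple roots of \(P\) are classes of smooth rational
curves.
\item There are distinct genus-one fibrations, with fibre classes
\(\phi,\phi'\), whose fibres contain none of these curves. There are
automorphisms \(\tau,\tau'\) acting by translations on the respective
fibres. For some \(0\ne a\in\Z a_0\) we have \(a\cdot\phi=0\) and
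\begin{equation}\label{eq:tau}
 \tau^nz=z+n(z\cdot\phi)a-n(z\cdot a)\phi
          -\tfrac12n^2a^2(z\cdot\phi)\phi\qquad(z\in\Lambda),
\end{equation}
and similarly for \(\tau'\).
\item There are an end vertex \(C'\) of \(\mathsf E_8\) and a vertex
\(C''\) of \(\mathsf D_{10}\) with the following property. Denote the other
sixteen simple roots by \(M_j\), and set
\[
 L=\{z\in\Lambda: z\cdot M_j=0\text{ for all }j,\ z\cdot(C'+C'')=0\}.
\]
Then \(\widehat L=L\oplus\Z\phi\) is primitive and \(\phi\cdot L=\Z\).
\end{enumerate}
\end{lemma}

\begin{proof}
Choose \(v_1\in\mathsf E_8\) whose products with the simple roots are
large, rapidly increasing odd primes. Then choose
\(v_2\in\mathsf D_{10}\) such that \(v=v_1+v_2\) satisfies
\begin{equation}\label{eq:v}
 v^2=-2d,\qquad |v\cdot p|>4\quad\text{for }0\ne p\in P,\ p^2\ge-8.
\end{equation}
There are many such \(v_2\): the norm equation has \(\gg d^4\) solutions,
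and only \(O(d^{7/2+\epsilon})\) of them lie in the finitely many excluded
affine hyperplanes. Applying the Weyl group, we make \(v\) positive on all
simple roots. Put \(\phi=h+v\), a primitive isotropic vector.

Let \(r=kh+la_0+r_P\) be a root of \(T^\perp\), where
\(k,l\in\frac12\Z\) and \(r_P\in\frac12P\). Then
\(-r_P^2=2+2d(k^2-l^2)\). If \(k=0\), it follows that \(r\in P\). If
\(k>0\), we claim that \(r\cdot\phi>0\). For \(l\ne0\) this is the
Cauchy--Schwarz inequality. For \(l=0\), the vector \(p=2(r-k\phi)\in P\)
satisfies \(k\,p\cdot v+p^2/4=-2\) and \(p\cdot v=2r\cdot\phi\), so
\(r\cdot\phi\le0\) contradicts \eqref{eq:v}.

Take the chamber containing \(h+\frac12v\) as the ample cone. Then (1)
holds, and \(\phi\) is nef and orthogonal to no root. The transvection
\eqref{eq:tau} with \(a=a_0\) fixes \(\phi\) and \(T\), so it preserves the
ample cone and comes from an automorphism. A power of this automorphism
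acts by translations on the fibres \cite[Section~3]{CD}. A second choice of
\(v_2\) gives \(\phi',\tau'\).

The numbers \(\phi\cdot M_j\) are coprime, so \(\widehat L\) is primitive.
Also \(2\in\phi\cdot P^\perp\subset\phi\cdot L\). Fix any \(C''\), and let
\(z'\in\mathsf E_8\) and \(z''\in\mathsf E_8^\perp\) be dual to \(C'\) and
\(C''\) with respect to the simple roots. Then \(z''-z'\in L\). Modulo
\(2\), the vector \(v_1\) is the Weyl vector of \(\mathsf E_8\), whose
coefficients at two of the end vertices are \(29\) and \(46\). For one of
these two choices of \(C'\), the number \(\phi\cdot(z''-z')\) is odd.
\end{proof}

The lattice \(L\) has rank five and contains \(P^\perp\). We write
\(s(z)=z\cdot C''\).

\subsection{Iterated translations}\label{subsec:twist}
Near a smooth fibre of \(\phi\), use a base coordinate \(b\) and a fibre
coordinate \(\zeta\) modulo \(\Z+\Z\vartheta(b)\). Then
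\(\tau(b,\zeta)=(b,\zeta+t(b))\), where \(t=t_1+t_2\vartheta\) with
\(t_1,t_2\) real. The Betti map \((t_1,t_2)\) is not locally constant
\cite[Section~3]{CD}, and
\[
 dt_1+\vartheta\,dt_2=\kappa\,db,\qquad \kappa=t'-t_2\vartheta'.
\]
Thus \(\kappa\ne0\) on a dense open set, where the Betti map is a local
diffeomorphism. Let \(D^\circ\) be the dense open set of points, off the
eighteen curves, at which the fibres of \(\phi\) and \(\phi'\) are smooth,
are transverse, have \(\kappa\ne0\), and meet the eighteen curves
transversely in distinct points. We use four facts, valid for both
\(\tau\) and \(\tau'\) and for every \(N\ge1\).
\begin{enumerate}
\item[(T1)] On a very general fibre, the orbits of \(\tau^N\) are dense.
\item[(T2)] Finitely many points on smooth fibres return simultaneously
close to themselves under \(\tau^{\pm n}\), for infinitely many
\(n\in N\Z\).
\item[(T3)] Near a point of \(D^\circ\), the map \(d\tau^n\) sends a
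continuous line field transverse to the fibres to lines converging to the
fibre direction as \(n\to\infty\).
\item[(T4)] If \(C\) is one of the eighteen curves and \(o\in D^\circ\),
then \(\tau^n(C)\) contains holomorphic discs converging to a disc about
\(o\) in the fibre. They miss the images of the other seventeen curves.
\end{enumerate}
The first two are properties of translations of tori. For (T3), the slope
of a line changes by \(n\kappa+O(1)\) after reduction modulo the periods.
For (T4), substitute \(b=b(o)+u/n\) in a local branch of \(C\). Its image
is given by \(\zeta=\zeta_n+\kappa u+o(1)\) with \(\zeta_n\) bounded,
uniformly for bounded \(u\).

\subsection{Reversing a class}
Let \(\rho''\) be the sum of the simple roots of \(\mathsf D_{10}\). Let
\(\rho'\) be either the sum of the simple roots of \(\mathsf E_8\), or this
sum plus the trivalent vertex \(M^*\). In both cases \(\rho'\) and
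\(\rho''\) are roots. For isotropic \(z\) near \(\omega\), let \(D_z\) be
the small deformation of \(D\) with period \(z\).

\begin{lemma}\label{lem:reverse}
There are an element \(w\) of the Weyl group of \(P\) and simple roots
\(C'_-,C''_-\) with \(wC'_-=-\rho'\) and \(wC''_-=-\rho''\), such that the
following holds. If \(z\in L_\C\) is isotropic and near \(\omega\), and
\(s(z)\ne0\), then there is an isomorphism \(D_z\to D_{w^{-1}z}\) inducing
\(w^{-1}\). As \(z\to\omega\), it converges to the identity away from the
eighteen curves.
\end{lemma}

\begin{proof}
The linear form equal to \(1\) on all \(M_j\) and to a small \(\delta>0\)
on \(-\rho',-\rho''\) defines a positive system in which \(-\rho'\) and
\(-\rho''\) are simple. Let \(w\) carry the standard positive system to
this one. In particular the roots \(w^{-1}M_j\) are positive.

Let \(\overline D\) be obtained by contracting the eighteen curves. The map
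\(\operatorname{Def}(D)\to\operatorname{Def}(\overline D)\) is the quotient
by the Weyl group, acting on periods, and each \(D_z\) is the minimal
resolution of the corresponding deformation of \(\overline D\)
\cite{BW,Mar}. This gives the isomorphism and its convergence. It induces
the unique element of the Weyl group which sends \(z\) to \(w^{-1}z\) and
keeps the positive roots orthogonal to \(z\) positive. Since \(s(z)\ne0\),
these roots are sums of the \(M_j\). Hence that element is \(w^{-1}\).
\end{proof}

\section{A family of K3 surfaces over a conic}\label{sec:family}

We now construct a family with many sections and with four fibres
isomorphic to \(D\). We then choose the isomorphisms so that the four
copies of \(L\) are in general position over \(\Z\). Every K3 surface
carries the probability measure defined by its holomorphic two-form.

\subsection{The family}
\begin{proposition}\label{prop:family}
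Let \(\delta>0\). For some arbitrarily large \(d\) there are a marked
family of K3 surfaces \(Z\to\Pone\), points \(q_1,\dots,q_4\), and
isometric embeddings \(j_i:T\to\Lambda\) such that:
\begin{enumerate}
\item \(j_1=2j_2+j_3+j_4\), the lattice \(W=j_2T\oplus j_3T\oplus j_4T\) is
primitive, \(W^\perp\) is negative definite without roots, and
\(j_3T\oplus j_4T\) is nondegenerate;
\item the period map \(q\mapsto[\eta(q)]\) is an isomorphism onto the
smooth conic of isotropic lines in \(\Pi=\sum\C j_i\omega\), and sends
\(q_i\) to \([j_i\omega]\);
\item there is a connected open set \(\mathcal S\) of sections, with normal
bundle \(\cO(1)^2\), whose image in \(Z_{q_i}\times Z_{q_j}\) has measure
greater than \(1-\delta\) whenever \(i\ne j\).
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. A conic.}
Let \(W_0\) be the orthogonal sum of the lattices with bases
\((x_2,x_3,x_4)\), \((y_2,y_3,y_4)\) and Gram matrices
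\[
 G_x=\begin{pmatrix}2&1&1\\1&2&-9\\1&-9&2\end{pmatrix},\qquad
 G_y=\begin{pmatrix}2&-4&-4\\-4&2&11\\-4&11&2\end{pmatrix}.
\]
Their signatures are \((2,1)\) and \((1,2)\). The vectors
\(x_1=2x_2+x_3+x_4\) and \(y_1=2y_2+y_3+y_4\) have square \(2\). The matrix
\(G_x+G_y\) is positive definite and \(G_x-G_y\) is nonsingular. Hence the
span of the isotropic vectors \(x_i+iy_i\) cuts out a smooth conic on which
\(\eta\cdot\bar\eta>0\). Embed \(W_0\) primitively in \(\Lambda\)
\cite[Corollary~1.12.3]{Nik}.

\step{Step 2. Sections of a Kummer family.}
Identify \(W_{0,\R}\) isometrically with the subspace of \(\Lambda_\R\)
coming from \(H^2(\R^4/\Z^4;\R)\) in the Kummer construction. A point
\(\eta\) of the conic is then a decomposable two-form on \(\C^4\), whose
kernel \(K_\eta\) contains no nonzero real vector. Distinct points of a
smooth conic are not orthogonal, so their kernels are complementary. The
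spaces \(\C^4/K_\eta\) therefore form the bundle \(\cO(1)^2\), with space
of sections \(\C^4\).

Take the Kummer surfaces of the tori \(\C^4/(K_\eta+\Z^4)\). The sections
meeting a two-torsion point form a locally finite union of quadric cones in
\(\C^4\). The others give a connected set of sections of the Kummer family,
with normal bundle \(\cO(1)^2\), which join almost all pairs of points in
any two fibres. A large relatively compact connected open subset satisfies
(3). The period map of the moduli space of marked K3 surfaces is a local
isomorphism \cite{BR}, so every nearby conic carries a small deformation of
this family. The sections persist because \(H^1(\cO(1)^2)=0\), and so does
(3), because evaluation in two fibres is a local isomorphism.

We obtain a nonempty open set \(O\subset\operatorname{Spin}(\Lambda_\R)\)
whose elements \(\gamma\) move the conic of Step~1 to a conic satisfying
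(3). Removing a locally finite union of proper analytic subsets, we may
assume that \((\gamma W_0)^\perp\) contains no root.

\step{Step 3. Integrality.}
Write \(\Lambda\otimes\Z_5=I\oplus I'\) with \(I,I'\) isotropic, in such a
way that \(W_0\to I\) is injective modulo \(5\). For even \(k\), let
\(a_k\in\operatorname{Spin}(\Lambda_{\Q_5})\) act by \(5^{-k}\) on \(I\)
and by \(5^k\) on \(I'\). Let \(K\) be the congruence subgroup of level
\(5\). The rational spin elements preserving \(\Lambda[1/5]\) form an
irreducible lattice in
\(\operatorname{Spin}(\Lambda_\R)\times\operatorname{Spin}(\Lambda_{\Q_5})\).
By the Howe--Moore mixing theorem \cite{HM}, this lattice contains an
element \(\gamma\in O\times Ka_kK\) for every large even \(k\). Then
\(W=5^k\gamma W_0\) lies in \(\Lambda\) and is primitive at every prime.
Set \(d=5^{2k}\), \(j_ix=5^k\gamma x_i\) and \(j_iy=5^k\gamma y_i\).
\end{proof}

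No root is algebraic on all fibres of \(Z\). We may therefore perform the
elementary modification of Burns--Rapoport \cite{BR} along any
\((-2)\)-curve in a fibre. It is an isomorphism off that curve and reflects
the K\"ahler chamber of that fibre. Finitely many such \emph{modifications}
produce any prescribed chambers in finitely many fibres. We keep the names
\(Z\) and \(\mathcal S\), discarding the sections that meet the modified
curves. Proposition~\ref{prop:family} remains true.

\subsection{Markings}
A \emph{marking} is a quadruple \(\gamma=(\gamma_i)\) of isometries of
\(\Lambda\) such that \(\gamma_i\) extends \(j_i\) and sends the positive
cone of \(D\) to that of \(Z_{q_i}\). Markings exist because primitive
embeddings of \(T\) are unique and \(T^\perp\) contains \(U\). After
modifications, a marking is induced by isomorphisms
\(\iota_i:D\to Z_{q_i}\). Fix one of the two elements \(w\) of
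Lemma~\ref{lem:reverse} and put \(\bar\gamma_2=\gamma_2w^{-1}\). Call the
marking \emph{good} if
\[
 \mathcal L=\gamma_1L+\bar\gamma_2L+\gamma_3\widehat L+\gamma_4\widehat L
\]
is primitive of rank \(20\), if \(\gamma_3\phi\cdot\gamma_4\phi\ne0\), and
if \(\gamma_3L\oplus\gamma_4L\) is nondegenerate. The only relation among
the summands of \(\mathcal L\) is then \(j_1=2j_2+j_3+j_4\).

\begin{lemma}\label{lem:good}
Let \(\gamma^0\) be a marking and \(G=\operatorname{SO}(T^\perp_\C)^4\).
Good markings are Zariski dense in \(\gamma^0G\). Let
\(u:\mathbb A^2\to G\) be given by polynomial matrices over \(\Z\), with
\(u(0)=1\). If \(\gamma\) is good and lies outside a proper algebraic
subset depending on \(u\), then for some \(N\ge1\) the marking
\(\gamma u(n)\) is good for all \(n\in N\Z^2\) outside a proper algebraic
subset.
\end{lemma}

\begin{proof}
The last two conditions for goodness are Zariski open and nonempty. For the
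first, start with \(W\) and add the four summands one at a time. At each
stage we have a primitive lattice \(\mathcal L'\supset j_iT\) of rank at
most \(16\). We must add the image of a primitive lattice
\(L'=T\oplus\langle b_1,\dots,b_r\rangle\), where \(r\le4\). The space
\(L'\cap T^\perp\) contains \(h\), so it is nondegenerate and its
\(\operatorname{SO}(T_\C^\perp)\)-orbit is open in the Grassmannian. Hence
the rank of \(\mathcal L'+\gamma_iL'\) drops only in codimension at least
three.

Cao and Huang \cite{CH} proved that the spin group of an indefinite
rational quadratic form of rank at least three retains strong approximation
off \(\infty\) after a closed subset of codimension at least two is
removed. So it suffices to make the sum primitive of full rank over each
\(\Z_p\). Here \(\Lambda_p\cong U^{11}\), and isometries between primitive
sublattices extend to \(\Lambda_p\) by Witt's theorem \cite{Kne}. Since
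\(\mathcal L'^\perp\) has rank at least six, it contains \(y_1,\dots,y_r\)
such that \(j_iT\oplus\langle y_k\rangle\) is primitive. This lattice lies
in a summand \(U^6\). In that summand, choose vectors \(b'_k\) having the
required products with \(j_iT\) and with \(b'_k\cdot y_l=\delta_{kl}\).
Correct their Gram matrix by adding vectors from the complementary
\(U^5\). Then \(b_k\mapsto b'_k\) extends \(j_i\) to an isometry
\(\gamma_i\) as required. Its determinant and spinor norm can be adjusted
on a copy of \(U\) in \(L'^\perp\). This proves density.

The rank of \(\mathcal L\) drops in codimension at least three in
\(\gamma^0G\). For general \(\gamma\), the surface \(\gamma u(\C^2)\)
misses this locus. By the Nullstellensatz, the \(20\times20\) minors of
the generators of \(\mathcal L\), as polynomials in \(n\), then generate an
ideal containing an integer \(N\ge1\). They are coprime at \(n=0\), hence
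at every \(n\in N\Z^2\).
\end{proof}

The next lemma singles out the classes to be killed by conifold
transitions.

\begin{lemma}\label{lem:Delta}
Let \(\gamma\) be good. There are \(B_3,B_4\in\operatorname{End}(L)\),
equal to the identity on \(T\), a vector \(\zeta\in L_\C\), and a lattice
\(\Delta\) of rank seven, with the following properties.
\begin{enumerate}
\item With \(\nu=\gamma_1-2\bar\gamma_2-\gamma_3B_3-\gamma_4B_4\),
\begin{equation}\label{eq:split}
 \Lambda=\Delta\oplus\bar\gamma_2L\oplus\gamma_3L\oplus\gamma_4L,
 \qquad \nu(L)\subset\Delta .
\end{equation}
\item The forms \(\omega\cdot z\), \(\omega\cdot B_3z\),
\(\omega\cdot B_4z\) on \(L_\C\) are independent and vanish at \(\zeta\).
The numbers \(s(\zeta)\), \(s(B_3\zeta)\), \(s(B_4\zeta)\) and
\(3s(\zeta)-s(B_3\zeta)-s(B_4\zeta)\) are nonzero.
\item There are roots \(\sigma_1,\dots,\sigma_{22}\) forming a basis of
\(\Lambda_\Q\), of which the first seven form a basis of \(\Delta\). All
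seven coordinates of \(\nu(\zeta)\) are nonzero. The quadratics
\(\sigma_k\cdot\eta(q)\) have simple and pairwise distinct zeros, which can
be chosen outside any given finite set.
\end{enumerate}
If \(\gamma_3\) or \(\gamma_4\) is multiplied on the right by \(\tau^n\),
then for all but finitely many \(n\) these statements hold with the same
\(\Delta\), \(\zeta\), \(\sigma_k\) and new \(B_i\). Statement (3) also
holds with \(\Lambda\), \(22\), \(j_1\omega\) in place of \(\Delta\),
\(7\), \(\nu(\zeta)\).
\end{lemma}

\begin{proof}
\emph{Step 1. The lattice.}
In this proof put \(e=\gamma_3\phi\) and \(e'=\gamma_4\phi\), and let
\(y_1,y_2\) be a basis of \(\mathcal L^\perp\). Since \(\phi\cdot L=\Z\),
the vector \(e\) lies in a copy of \(U\) inside \(\mathcal L\). Its
complement \(U^2\oplus\mathsf E_8^2\) contains \(y_1,y_2\). By Eichler's
criterion it contains a root \(r\) with \(r\cdot y_2=1\). Choose
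\(u\in\Lambda\) with \(u\cdot y_1=u\cdot e=1\) and \(u\cdot y_2=0\). Then
\(\Lambda=\mathcal L\oplus\langle r,u\rangle\), and (1) holds for any
\(B_3,B_4\) with
\[
 \Delta=\Delta_0\oplus\nu(L),\qquad \Delta_0=\langle e,e',r,u\rangle .
\]

The lattice \(\langle e,e',r\rangle\) is nondegenerate, and \(u\) ranges
over a coset of rank \(19\). So \(\Delta_0\) is nondegenerate for general
\(u\). For general \(u\) it is also orthogonal to no \(\eta(q)\). Indeed,
\(e\cdot\eta(q)\not\equiv0\) because \(W^\perp\) is definite, and
\(\eta(q)\notin\langle y_1,y_2,e\rangle_\C\) because the projection of this
space to \(W_\C\) is spanned by a real vector.

As \(B_3,B_4\) vary, the three generators of \(\nu(L)\) range independently
over cosets of \(\gamma_3L\oplus\gamma_4L\). The form on the projection of
this lattice to \(\Delta_0^\perp\) has rank at least \(10-4\). Hence
\(\Delta\) is nondegenerate for general \(B_i\). Condition (2) is Zariski
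open in \((B_3,B_4)\). To see that it is nonempty, take a basis
\(b_1,b_2,b_3\) of \(L_\C\cap T^\perp\) with \(s(b_3)\ne0\). Let \(B_3\)
and \(B_4\) send it to \((\bar\omega,0,b_3)\) and \((0,\bar\omega,b_3)\),
and let \(\zeta=b_3\). Note that (2) implies \(\zeta\notin T_\C\), so
\(\nu(\zeta)\ne0\).

\step{Step 2. The roots.}
Write \(\langle e,u\rangle=\langle e,f\rangle=U\) and
\(\Delta=U\oplus\Delta'\). The root \(r'=r-(r\cdot u)e\) extends to a basis
\(r',v_1,\dots,v_4\) of \(\Delta'\). Then
\[
 f-e,\qquad r',\qquad r'+e,\qquad f+v_k-(1+\tfrac12v_k^2)e
\]
is a basis of \(\Delta\) consisting of roots. By Borel's density theorem,
\(\operatorname{SO}(\Delta)\) is Zariski dense in
\(\operatorname{SO}(\Delta_\C)\). Apply a general element to this basis.
The coordinates of \(\nu(\zeta)\) become nonzero by irreducibility. Each
\(\sigma_k\cdot\eta\) becomes a general member of a linear system without
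base points. Two of them have no common zero, since the orbit of
\(\sigma_l\) under the stabilizer of \(\sigma_k\) affinely spans a
translate of \(\sigma_k^\perp\subset\Delta_\C\). Complete the basis by
general roots of \(\Lambda\). The same argument applies to \(\Lambda\)
itself.

\step{Step 3. Translation.}
The automorphism \(\theta z=z+(z\cdot\phi)a\) of \(L\) fixes \(T\) and
preserves the forms \(s(z)\) and \(\omega\cdot z\). By \eqref{eq:tau},
\(\tau^nz\equiv\theta^nz\) modulo \(\phi\). Since \(\gamma_i\phi\in\Delta\)
for \(i=3,4\), we may replace \((\gamma_i,B_i)\) by
\((\gamma_i\tau^n,\theta^{-n}B_i)\) in (1) and (2). The coordinates of
\(\nu(\zeta)\) become polynomials in \(n\) which are nonzero at \(n=0\).
\end{proof}

\section{The graph and the curves}\label{sec:curves}

In this section we fix the pattern of the gluing and find two kinds of
curves: those which will be contracted, and cycles which will become
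elliptic curves.

Take a four-valent graph in \(\Sigma_g\) whose faces are discs bounded by
simple cycles of length at least three, for example the medial graph of a
triangulation. Call its vertices \emph{crossings}. Insert a \emph{loop
vertex} in the middle of each edge and attach a \emph{loop} to it. The
result is a four-valent graph \(\mathsf G\); its edges other than loops are
called \emph{links}. Number the four \emph{ends} at each vertex, so that a
loop joins ends \(1\) and \(2\). Ends \(1,3,4\) of a loop vertex are
\emph{positive}, and all other ends are \emph{negative}. Thus each edge has
one end of each sign.

A \emph{circuit} is a loop or the boundary of a face. To each circuit we
assign its own \emph{marked} end. For a loop, take end \(3\) of its vertex.
For a face, take end \(1\) of a loop vertex on its boundary; by Hall's
theorem these vertices can be chosen distinct.

Apply Proposition~\ref{prop:family} with \(1/\delta\) larger than the
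length of every circuit. At each vertex place a copy of \(Z\), with
isomorphisms \(\iota_i:D\to Z_{q_i}\) for the four ends. The
\emph{centres} at an end are the images under \(\iota_i\) of the following
curves. At a positive end they are the eighteen curves, with \(M^*\)
counted twice if the end is marked. Their sum is \(\rho'+\rho''\), and
Lemma~\ref{lem:reverse} gives an element \(w\) for that edge. At the
negative end of the edge the centres are \(C'_-,C''_-\). We write
\(C'_i,C''_i\) for \(C',C''\) or \(C'_-,C''_-\), according to the sign of
end \(i\).

A \emph{chain} is either one section at a vertex, or a collection of
sections, one for each vertex of a circuit, such that the two points at the
ends of each edge of the circuit correspond to the same point of \(D\). The
ends not used for such a matching are \emph{free}. Evaluation of sections
in two fibres is a local isomorphism. So the chains of a given type form a
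manifold, whose dimension is the number of free ends. We require the
following chains, each meeting a prescribed centre at every free end.
\begin{itemize}
\item At each vertex, a section \(R_0\) meeting every \(C'_i\), and
sections \(R_1,\dots,R_4\), where \(R_i\) meets \(C''_i\) and the \(C'_j\)
with \(j\ne i\).
\item For each marked end, a section \(R^*\) meeting \(M^*\) there and
\(C'_j\) at the other ends.
\item For each circuit, a chain meeting \(M^*\) at the marked end of that
circuit and \(C'_j\) at its other free ends.
\end{itemize}
Such a chain is \emph{regular} if these conditions cut it out transversely
and it meets the images of the eighteen curves only as prescribed.

\begin{proposition}\label{prop:curves}
The modifications and the isomorphisms \(\iota_i\) can be chosen so that
the following hold.
\begin{enumerate}
\item All the required chains exist and are regular. Their sections lie in
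\(\mathcal S\) and are pairwise disjoint.
\item At each loop vertex, (1)--(3) of Lemma~\ref{lem:Delta} hold, with the
element \(w\) of its loop. At each crossing, the last assertion of that
lemma holds; here we put \(\Delta=\Lambda\).
\item At each vertex the roots \(\sigma_k\) are represented by smooth
rational curves with normal bundle \(\cO(-1)^2\). These lie in distinct
fibres other than the \(Z_{q_i}\), and miss the sections in (1).
\end{enumerate}
\end{proposition}

\begin{proof}
We shall compose the \(\iota_i\) with automorphisms of \(D\). Doing so in
the same way at both ends of an edge moves the centres and does not change
the matching. Start with arbitrary markings at the crossings and general
good markings at the loop vertices. By Lemma~\ref{lem:good}, the latter
remain good and general through Steps~1, 3 and~4, provided that the
exponents used there are sufficiently divisible and avoid a proper
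algebraic subset. We assume this tacitly.

The normal bundle \(\cO(1)\otimes\C^2\) identifies the projectivized
tangent planes of the fibres along a section. Let
\(l_i\in\mathbb P(\C^2)\) be the direction of the fibration \(\phi\) at end
\(i\). If \(l_k\ne l_m\), the infinitesimal deformations of the section
that are tangent to \(l_k\) and \(l_m\) at these ends define an isomorphism
between the tangent planes at the other two ends. This \emph{passage map}
has eigenlines \(l_k,l_m\). Its two eigenvalues are distinct and
independent of \(l_k,l_m\).

\step{Step 1. Chains along loops.}
At a loop vertex take a very general section, with all four points in
\(D^\circ\). Let \(o_1,o_2\in D\) be its points at ends \(1,2\). We may
assume that \(l_1\) differs from the direction of \(\phi'\) at end \(2\);
otherwise use \(\tau\phi'\) and \(\tau\tau'\tau^{-1}\) in this step. The
\(\phi\)-fibre through \(o_1\) meets the \(\phi'\)-fibre through \(o_2\)
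transversely. By (T1) and (T2), for infinitely many \(n\) there are
infinitely many \(m\) such that \(\tau'^m\tau^no_1\) is close to \(o_2\).
Replace \(\iota_2\) by \(\iota_2\tau'^m\tau^n\). A nearby section is then a
chain along the loop, and by (T3) it has \(l_1\ne l_2\) if \(m\) is large.
Since \(\mathcal S\) is connected, \(l_1\ne l_2\) also holds for a general
section at this vertex.

\step{Step 2. The other chains.}
Choose independent random points of \(D\) on the edges of a face. By
Proposition~\ref{prop:family}(3), with positive probability all consecutive
pairs are joined by sections. So chains of all types exist, if we ignore
the centres. Choose the remaining chains generally. Then all sections are
disjoint, all their points at the ends lie in \(D^\circ\), and
\(l_1\ne l_2\) for all sections at loop vertices.

\step{Step 3. Transversality.}
We want the base coordinates of \(\phi\) at the free ends to be local
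coordinates on each manifold of chains. This is the nonvanishing of a
determinant which is linear in the conormal of each direction \(l_i\) at a
free end. We claim that it does not vanish identically as a function of
those directions which belong to links.

For a single section, choose \(l_1\ne l_2\), and then \(l_3,l_4\) not
related by the passage map. For a circuit, the condition is that the
composite of the passage maps and matchings has no eigenvalue \(1\). Write
this composite as \(BA\), where \(A\) is a passage map whose eigenlines
both belong to links. We may assume that \(B\) is not scalar. For a loop
this holds because \(Bl_2=l_1\), and for a face we use the freedom at a
second crossing. As \(A\) runs through its conjugacy class, the determinant
of \(BA\) is constant and its trace is not. This proves the claim.

Now compose both isomorphisms of a link with \(\tau'^m\). By (T2) and (T3)
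there is an infinite set of \(m\) for which all our points on this link
stay in \(D^\circ\), and for which the directions at each of these points
are pairwise distinct. A link carries at most one free end of a given
chain. So if the exponent of each link ranges over \(n\) of its admissible
values, the proportion of choices for which some determinant vanishes is
\(O(1/n)\). We fix a choice for which none does.

\step{Step 4. Centres on loops.}
Compose both isomorphisms of each loop with \(\tau^n\), for large \(n\). By
(T4), near each point at a free end the prescribed centre has a branch
whose equation converges to the base coordinate of \(\phi\). By Step~3,
small displacements of the chains meet these branches, and the equations of
the branches can replace the base coordinates in our coordinate systems.
The chain along the loop is not displaced, and by (T2) we can keep its
matched point off the eighteen curves.

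\step{Step 5. Curves in the fibres.}
Consider the deformations of a chain which preserve the conditions imposed
in Step~4. For each of its sections, evaluation in some fibre is a
submersion. This is clear for a chain along a loop and for a single section
at a crossing. In the other cases it follows from \(l_1\ne l_2\), since the
sections of a face at its loop vertices move independently. Evaluation is
therefore a submersion for all \(q\) outside a finite set.

Apply Lemma~\ref{lem:Delta}, avoiding this set and the \(q_i\). For each
\(k\), modify the fibre over one zero of \(\sigma_k\cdot\eta\) so that
\(\sigma_k\) becomes the class of an irreducible curve. Its normal bundle
is \(\cO(-1)^2\), because the zero is simple. A small general deformation
of the chains, preserving the conditions of Step~4, avoids these curves and
all the modified curves.

\step{Step 6. Centres on links.}
Repeat Step~4 for the links, one at a time. A chain with a matched point on
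a link has no free end on it, so (T2) applies as before. The properties
obtained earlier persist under small displacements. Statement (2) is
preserved for large \(n\) by Lemma~\ref{lem:Delta}.
\end{proof}

\section{Deformations of the blocks}\label{sec:blocks}

We show that, once the curves just constructed are contracted, the periods
of the four boundary surfaces of a block can be varied independently.

Fix a vertex. Let \(Y\to Z\) be the successive blow-up of the centres, each
taken in the strict transform of its fibre. At a marked end, perform the
two blow-ups of \(M^*\) last. Let \(F\) be the class of a fibre and \(E_k\)
the total transforms of the exceptional divisors. Let \(D_i\cong D\) be the
strict transform of \(Z_{q_i}\), and put \(\mathcal D=\sum D_i\). The
normal class \(N_i\) of \(D_i\) is minus the sum of the centres at end
\(i\). The period map has degree two, so \(K_Z=-4F\) and
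\(K_Y=-\mathcal D\). We have
\[
 H^2(Y;\Z)=\Z F\oplus\Lambda\oplus\bigoplus\Z E_k,
\]
where \(\Lambda\subset H^2(Z;\Z)\) is the annihilator of the sections in
\(\mathcal S\). By regularity, the strict transforms of \(R_0,\dots,R_4\)
and of the \(R^*\) have normal bundle \(\cO(-1)^2\) and miss
\(\mathcal D\). Contracting these curves and all \(\sigma_k\) gives a nodal
threefold \(\overline Y\).

Let \(Y^\circ\) be the complement in \(Y\) of tubular neighbourhoods of
\(\mathcal D\) and of the contracted curves. Let \(\Omega\) be any closed
three-form on \(Y^\circ\). Integration over the normal circles of \(D_i\),
divided by \(2\pi i\), gives \emph{residues} \(\omega_i\in H^2(D;\C)\). The
boundary component \(S^2\times S^3\) around a contracted curve \(R\) gives
a period \(t_R\) over \(S^3\). With a suitable common normalization of the
\(t_R\), Stokes' theorem reads
\begin{equation}\label{eq:stokes}
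 \sum_i\omega_i\cdot\xi|_{D_i}=\sum_Rt_R\,(\xi\cdot R)
 \qquad\text{for all }\xi\in H^2(Y;\C).
\end{equation}
Put \(\Lambda_i=L\) at a positive end and \(\Lambda_i=N_i^\perp\) at a
negative end. Taking \(\xi=F\), \(\xi=E_k\) and \(\xi\in\Lambda\) shows
that \eqref{eq:stokes} is equivalent to
\begin{equation}\label{eq:periods}
\begin{gathered}
 \omega_i\in\Lambda_{i,\C},\qquad t_{R^*}=0,\qquad
 t_{R_i}=\omega_i\cdot C''_i,\qquad t_{R_0}=-\sum_{i=1}^4t_{R_i},\\
 \sum_kt_{\sigma_k}\sigma_k=\sum_i\gamma_i\omega_i .
\end{gathered}
\end{equation}
Normalize the logarithmic volume form of \((Y,\mathcal D)\) so that its
residues are \((\omega,-2\omega,-\omega,-\omega)\). Since
\(H^1(\overline Y,\cO)=0\), such a form exists on every small deformation
of \((\overline Y,\mathcal D)\). For a holomorphic volume form on a
deformation of a node, \(t_R\) is a unit times the smoothing parameter.

\begin{proposition}\label{prop:block}
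We have \(\operatorname{Ext}^2(\Omega^1_{\overline Y}(\log\mathcal D),\cO)=0\).
The small deformations of \((\overline Y,\mathcal D)\), with a choice of
logarithmic volume form, therefore form a manifold. The residue map from
this manifold to the product of the isotropic cones of the
\(\Lambda_{i,\C}\) is a submersion.
\end{proposition}

\begin{proof}
\emph{Step 1. The obstruction space.}
Let \(\varpi:Z\to\Pone\) be the projection. Then
\(H^1(Z,\varpi^*\Omega^1_{\Pone})=\C F\), and
\[
 H^1(Z,\Omega^1_{Z/\Pone})=H^0(\Pone,\eta^\perp/\eta),\qquad
 \eta^\perp/\eta\cong(\Pi^\perp\otimes\cO)\oplus\cO .
\]
The connecting map is the product with the Kodaira--Spencer class, and it
is injective on the last summand. Classes in \(\Pi^\perp\) vanish in
\(H^2(Z,\cO)=H^0(R^2\varpi_*\cO)\), so they come from \(H^1(Z,d\cO)\). It
follows that
\[
 H^1(Y,\Omega^1)=\C F\oplus\Pi^\perp\oplus\bigoplus\C E_k ,
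\]
compatibly with degrees on curves. The sheaf
\(\Omega^1_Y(\log\mathcal D)(-\mathcal D)\) is the kernel of
\(\Omega^1_Y\to\Omega^1_{\mathcal D}\). Its first cohomology group is thus
the subspace \(\mathcal H\) of those \(\xi\) with
\(\xi|_{D_i}\in\C\omega\) for all \(i\). By Serre duality, \(\mathcal H^*\)
is the second cohomology of the logarithmic tangent sheaf.

Write \(\mathbf T^k=\operatorname{Ext}^k(\Omega^1_{\overline Y}
(\log\mathcal D),\cO)\). Friedman's description of the local-to-global
sequence \cite[Section~4]{Fri}, \cite[Section~8]{Fri2}, which is local at
the nodes, gives an exact sequence
\begin{equation}\label{eq:friedman}
 \mathbf T^1\longrightarrow\bigoplus_R\C\longrightarrow\mathcal H^*
 \longrightarrow\mathbf T^2\longrightarrow0 .
\end{equation}
The first map is \((dt_R)\), and the second sends the generator indexed by
\(R\) to a nonzero multiple of \(\xi\mapsto\xi\cdot R\). Suppose that
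\(\xi\in\mathcal H\) vanishes on all contracted curves. The \(\sigma_k\)
show that its component in \(\Pi^\perp\) is zero. Restriction to
\(\mathcal D\) then shows that \(\xi\) is a combination of \(F\) and of the
differences of the two classes \(E_k\) over a repeated centre. The curves
\(R_0\) and \(R^*\) give \(\xi=0\). Hence \(\mathbf T^2=0\).

\step{Step 2. The residue map.}
A tangent vector \((\dot\omega_i)\) to the product of cones satisfies
\(\dot\omega_i\cdot\omega=0\). Define \((\dot t_R)\) from it by
\eqref{eq:periods}. By \eqref{eq:stokes}, this vector annihilates
\(\mathcal H\). For the same reason the image of \(\mathbf T^1\) in
\eqref{eq:friedman} annihilates \(\mathcal H\), and by dimension it is the
whole annihilator. So some first-order deformation has periods
\((\dot t_R)\). Subtracting it, we may assume that all \(\dot t_R\) vanish.

Now \(\sum\gamma_i\dot\omega_i=0\), and each \(\dot\omega_i\) is orthogonal
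to the centres at end \(i\). Four nearby isotropic vectors with sum zero
determine a nearby conic with four marked points, and hence a deformation
of \(Z\) with these residues. The centres persist to first order, because
their periods remain zero. Curves with normal bundle \(\cO(-1)^2\) persist
as well. Blowing up and contracting gives the required first-order
deformation.
\end{proof}

\section{Holomorphic gluing}\label{sec:gluing}

We now deform the blocks until their boundary surfaces match, and smooth
their union. Call \(R_0,\dots,R_4\) and the \(\sigma_k\in\Delta\) the
\emph{surgery curves}. We must smooth their nodes and retain all the
others.

Let \(U_v\) be the complement of a tubular neighbourhood of \(\mathcal D\)
in the block \(Y\) at the vertex \(v\). The isomorphism of
Lemma~\ref{lem:reverse} sends the normal class at the positive end of an
edge to minus the normal class at its negative end. So the \(U_v\) glue
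along their boundaries to a closed smooth manifold \(X^\flat\).

\begin{proposition}\label{prop:glue}
There is a compact complex threefold \(X_1\) with \(c_1(X_1)=0\), obtained
as a smooth manifold from \(X^\flat\) by surgery on the surgery curves. It
contains disjoint smooth elliptic curves, one for each circuit, which are
smoothings of the corresponding chains. Their normal bundles have degree
zero and no nonzero sections.
\end{proposition}

\begin{proof}
\emph{Step 1. Matching the periods.}
At each loop vertex, let \(z\in L_\C\) vary near \(\omega\) subject to
\[
 z^2=(B_3z)^2=(B_4z)^2=0 .
\]
By Lemma~\ref{lem:Delta}(2), this is a manifold, and \(\zeta\) is tangent
to it. Prescribe the residues
\begin{equation}\label{eq:residues}
 (\omega_1,\omega_2,\omega_3,\omega_4)=(z,-2w^{-1}z,-B_3z,-B_4z).
\end{equation}
At the negative end of a link, prescribe
\begin{equation}\label{eq:match}
 \omega_-=-\lambda\,w^{-1}\omega_+,
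\end{equation}
where \(\lambda\) varies freely near the value given by the original
residues. On a loop, \eqref{eq:match} holds with \(\lambda=2\).
Proposition~\ref{prop:block} realizes all these residues by deformations of
the blocks.

We read off the periods from \eqref{eq:periods}. At a loop vertex,
\[
 (t_{R_1},\dots,t_{R_4})=\bigl(s(z),2s(z),-s(B_3z),-s(B_4z)\bigr),
 \qquad \sum t_{\sigma_k}\sigma_k=\nu(z)\in\Delta_\C .
\]
By Lemma~\ref{lem:Delta}, the period of each surgery curve has nonzero
derivative along \(\zeta\), and the other periods vanish identically. At a
crossing, the four residues can be rescaled independently. Since all
coordinates of \(j_1\omega\) are nonzero, no period vanishes identically
there.

Choose parameters close to the original ones for which all surgery curves
have nonzero period. Exactly their nodes are smoothed. In particular
\(s(\omega_+)\ne0\) on every edge. Gluing the deformed blocks by
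Lemma~\ref{lem:reverse} gives a compact complex space \(X_0\). It has some
isolated nodes, and normal crossings along K3 surfaces whose two normal
bundles are dual.

\step{Step 2. Unobstructedness.}
The last property says that \(X_0\) is \(d\)-semistable. It therefore has a
logarithmic structure over the standard log point. Its logarithmic
deformations have tangent and obstruction spaces
\(\mathbf T^k_{X_0}=\operatorname{Ext}^k(\Omega^1_{X_0}(\log),\cO)\), for
\(k=1,2\); see \cite{KN,Kat}, together with the usual theory for
hypersurface singularities at the nodes. The normalization sequence gives
\[
 \mathbf T^1_{X_0}\to\bigoplus_v\mathbf T^1_v\to
 \bigoplus_eH^1(D_e,\mathcal A_e)\to\mathbf T^2_{X_0}\to
 \bigoplus_v\mathbf T^2_v .
\]
Here \(D_e\) is the surface on the edge \(e\), and \(\mathcal A_e\) is the
Atiyah algebra of its normal bundle. Thus \(H^1(D_e,\mathcal A_e)\)
consists of the first-order deformations of \(D_e\) preserving the normal
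class. Proposition~\ref{prop:block} remains valid for the deformed blocks,
by semicontinuity. So the last term vanishes. The second arrow is onto,
since we may vary the negative ends and fix the positive ones. Hence
\(\mathbf T^2_{X_0}=0\).

There is consequently a formal deformation over a smooth base with tangent
space \(\mathbf T^1_{X_0}\oplus\C\partial_\varepsilon\), having local
equation \(xy=\varepsilon\) along every \(D_e\). Apply Artin approximation
\cite{Art} to its classifying map into the Kuranishi space of \(X_0\). This
gives an analytic deformation \(\mathcal X\to\mathcal B\), over a smooth
germ, which agrees with it to first order.

\step{Step 3. Twisted volume forms.}
By \eqref{eq:match}, the dualizing sheaf of \(X_0\) is a flat line bundle
pulled back from \(\mathsf G\), determined by the numbers \(\lambda\).
Moreover \(H^1(X_0,\cO)=H^1(\mathsf G;\C)\). These classes extend to
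\(\mathcal X\), so by base change and Nakayama's lemma they generate the
first direct image of \(\cO_{\mathcal X}\). The exponential sequence shows
that the relative dualizing sheaf has the same description, with
holomorphic functions \(\lambda\) on \(\mathcal B\).

We thus have holomorphic volume forms on the pieces \(Y^\circ\) of every
nearby fibre, depending holomorphically on the fibre. Their residues and
periods satisfy \eqref{eq:periods}. Equation \eqref{eq:match} continues to
hold: it is the residue condition where \(D_e\) persists, and Stokes'
theorem on the neck where \(D_e\) is smoothed.

\step{Step 4. Keeping the remaining nodes.}
Consider the map with one component for each loop vertex,
\[
 \Phi=(\lambda-2,\ \omega_3+B_3\omega_1,\ \omega_4+B_4\omega_1):
 \mathcal B\longrightarrow\prod(\C\oplus L_\C\oplus L_\C),
\]
where \(\lambda\) belongs to the loop. It vanishes at the origin. We claim
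that its differential maps \(\mathbf T^1_{X_0}\) onto the target. By
Proposition~\ref{prop:block} and the sequence in Step~2, we can vary
\(\lambda\) freely and \(\omega_1,\omega_3,\omega_4\) freely in their
cones, letting the negative ends follow according to \eqref{eq:match}. The
form on each block is determined only up to a scalar, but this does not
affect \(d\Phi\) at a zero of \(\Phi\). The claim now follows from the
independence of the three forms in Lemma~\ref{lem:Delta}(2), which is an
open condition.

Hence \(\Phi^{-1}(0)\) contains a disc on which \(\varepsilon\) is a
coordinate. Over this disc every \(D_e\) is smoothed, and
\eqref{eq:residues} holds for some \(z\in L_\C\), which need no longer be
isotropic. By \eqref{eq:periods} and \(\nu(L)\subset\Delta\), the periods
of all remaining nodes vanish, so these nodes persist. Let \(X_1\) be a
fibre with small \(\varepsilon\ne0\), with its nodes resolved as they were
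in \(Y\). It has the stated smooth type. Its canonical bundle is pulled
back from a graph, so \(c_1(X_1)=0\).

\step{Step 5. The elliptic curves.}
The strict transform of a section in the chain of a circuit meets
\(\mathcal D\) transversely in two points and misses the contracted curves.
Its normal bundle is a subsheaf of \(\cO(1)^2\) of degree zero, so it moves
in an unobstructed two-dimensional family. Regularity says that the
matching equations for these families have a transverse solution. The
gluing maps converge to the identity near the matched points, by
Lemma~\ref{lem:reverse}. So the solution persists on \(X_0\), if the
parameters in Step~1 were close enough to the original ones.

We obtain a cycle of rational curves in \(X_0\), transverse to the double
locus. Its normal bundle has degree zero and \(H^0=0\), hence also
\(H^1=0\). The cycle therefore deforms with \(X_0\). Near each of its nodes
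the deformed curve is a graph over \(xy=\varepsilon\), so it is a smooth
elliptic curve. Its normal bundle has no sections by semicontinuity.
\end{proof}

\section{Hopf transformations and the diffeomorphism type}
\label{sec:topology}

It remains to impose the relations of the surface group and to recognize
the resulting manifold.

\subsection{Hopf transformations}
The following operation is due to Tsuji \cite{Tsu} and, in this generality,
to Viaclovsky \cite[Theorem~4.2]{Via}. We include a proof, since we need to
follow the first Chern class.

\begin{lemma}\label{lem:hopf}
Let \(E\) be an elliptic curve in a complex threefold, whose normal bundle
has degree zero and no nonzero sections. Let \(\mu\in\pi_1(E)\) be
primitive, and let \(V\) be the solid torus with boundary \(E\) and
meridian \(\mu\). One can replace \(E\) by a Hopf surface \(H\), without
changing the complement, so that a neighbourhood \(E\times B^4\) becomes
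\(V\times S^3\) and \(\mu\) becomes the positive meridian of \(H\). A given
smooth trivialization of the canonical bundle near \(E\) can be made to
have any sufficiently large winding number around \(H\).
\end{lemma}

\begin{proof}
The normal bundle is semistable, so it is an extension of \(L_2\) by
\(L_1\), two line bundles of degree zero. Write \(L_1\oplus L_2\) as the
quotient of \(\C^*\times\C^2\) by
\[
 (u,z_1,z_2)\longmapsto(qu,\alpha_1z_1,\alpha_2z_2),\qquad 0<|q|<1,
\]
with the unit circle in \(u\) representing \(\mu\). Put
\(p_j=-\log|\alpha_j|/\log|q|\). Then \(t=\log u\) and
\(\zeta_j=u^{p_j}z_j\) are local coordinates with unitary holonomy.
Replacing \(z_j\) by \(z_j/u\) increases \(p_j\) by one. Arrange that
\(p_2-p_1\) and \(2p_1-p_2\) are both large. The action extends freely and
properly to \(\C\times(\C^2\setminus0)\). The quotient is the union of the
complement of the zero section and the Hopf surface \(H=\{u=0\}\). Its
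subset \(|\zeta|\le\epsilon\) is a disc bundle over \(H\), diffeomorphic to
\(V\times S^3\).

Use a smooth splitting of the normal bundle and a tubular neighbourhood to
transfer the given complex structure to this model. Its Beltrami tensor
vanishes along \(E\). The linear part of the coefficients of
\(d\bar t\otimes\partial_{\zeta_j}\) is the extension class, a multiple of
\(\zeta_2\,d\bar t\otimes\partial_{\zeta_1}\). In the coordinates
\((u,z)\), the derivatives of order \(m\) of the tensor are therefore
\[
 O\bigl(|u|^{p_2-p_1-1-m}\bigr)+O\bigl(|u|^{2p_1-p_2-1-m}\bigr).
\]
So the almost complex structure extends over \(H\) with as many derivatives
as we wish. Its Nijenhuis tensor vanishes by continuity, and the
Newlander--Nirenberg theorem applies. Finally, increasing either \(p_j\) by
one increases the winding number by one.
\end{proof}

Apply the lemma to each elliptic curve of Proposition~\ref{prop:glue}, with
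\(\mu\) running once around the circuit, in either direction. Call the
resulting compact complex threefold \(X\).

\subsection{The homotopy groups}
\begin{proposition}\label{prop:homotopy}
We have \(\pi_1(X)\cong\pi_1(\Sigma_g)\), \(\pi_2(X)=0\) and
\(\chi(X)=4-4g\).
\end{proposition}

\begin{proof}
\emph{Step 1. The fundamental group.}
Let \(K\) be obtained from \(X^\flat\) by attaching a three-cell along each
surgery curve and the solid torus \(V\) along each elliptic curve. This
space is homotopy equivalent to the trace of all the surgeries. The trace
is also obtained from \(X\) by attaching cells of dimension at least four.
So \(X\) and \(K\) have the same \(\pi_1\) and \(\pi_2\).

The classes \(N_i\) are primitive. The boundary components of \(U_v\) are
therefore simply connected, with second homology \(N_i^\perp\). Since \(Y\)
is simply connected, so is \(U_v\). Hence
\(\pi_1(X^\flat)=\pi_1(\mathsf G)\). The solid tori attach one two-cell
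along each circuit. With these cells, \(\mathsf G\) becomes a two-complex
\(\Sigma'\simeq\Sigma_g\). Thus \(\pi_1(K)=\pi_1(\Sigma_g)\), and the loops
are trivial in this group.

\step{Step 2. The homology of a block.}
The group \(H_2(U_v)\) consists of the classes in \(H_2(Y)\) of degree zero
on every \(D_i\). We identify the classes of degree zero on \(F\) and on
all \(E_k\) with \(\Lambda\). At a marked end, the strict transform of the
first exceptional divisor over \(M^*\) is a compact surface in \(U_v\).
Call it the \emph{marker}. Its class is the difference of the two classes
\(E_k\) over \(M^*\).

Let \(c\in H_2(U_v)\) have degree zero on the markers. After subtracting a
multiple of \(R_0\), we have \(F\cdot c=0\). As \(P\) is primitive, there
are classes \(c_i\in H_2(D_i)\) whose products with the centres are the
numbers \(E_k\cdot c\). They lie in \(N_i^\perp\), because
\(D_i\cdot c=0\). So \(c\) lies in the span of \(R_0\), of \(\Lambda\), and
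of the boundary groups \(N_i^\perp\). Comparing degrees also shows that a
boundary class \(z\in\Lambda_i\) has image
\begin{equation}\label{eq:boundary}
 \gamma_iz+(z\cdot C''_i)(R_i-R_0)\in H_2(U_v).
\end{equation}

\step{Step 3. The second homotopy group.}
Pass to the universal cover \(\widetilde K\). The universal cover of
\(\Sigma'\) has no nonzero two-cycles, so a two-cycle of \(\widetilde K\)
involves none of the new two-cells. By Mayer--Vietoris,
\(H_2(\widetilde K)\) is generated by the homology of the lifts of the
\(U_v\). Each elliptic curve lifts to \(\widetilde K\), where it bounds.
Each lift meets just one lift of a marker, and does so once; every lift of
a marker occurs. Hence we need only consider classes of degree zero on all
markers. By Step~2, it suffices to show that \(\Lambda\) and the boundary
groups vanish in \(H_2(\widetilde K)\) at every vertex.

At a crossing, \(\Lambda=\Delta\) is spanned by surgery curves. All four
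ends are negative, so the boundary groups vanish by \eqref{eq:boundary}. At
a loop vertex, the boundary groups at ends \(3\) and \(4\) are shared with
crossings. They vanish, and by \eqref{eq:boundary} so do \(\gamma_3L\) and
\(\gamma_4L\). Since \(\nu(L)\subset\Delta\) vanishes, we get
\[
 \gamma_1z=2\bar\gamma_2z\qquad(z\in L).
\]
The loop lifts to a loop and identifies ends \(1\) and \(2\) by \(w^{-1}\).
With \eqref{eq:boundary}, this gives
\[
 \gamma_1z=\bar\gamma_2z\qquad(z\in L).
\]
Thus \(\bar\gamma_2L\) vanishes, and so does \(\Lambda\), by
\eqref{eq:split}. The boundary group at the negative end \(2\) now vanishes
by \eqref{eq:boundary}, and it equals the one at end \(1\). Therefore
\(\pi_2(X)=H_2(\widetilde K)=0\).

\step{Step 4. The Euler characteristic.}
We have \(\chi(Z)=48\). Each blow-up adds \(2\), removing \(\mathcal D\)
subtracts \(96\), and each surgery curve subtracts \(2\). Hopf
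transformations do not change \(\chi\). A crossing has \(8\) centres and
\(27\) surgery curves, so it contributes \(-86\). A loop vertex has \(56\)
centres, apart from repetitions, and \(12\) surgery curves, so it
contributes \(40\). If there are \(n\) crossings and \(m\) faces, then
there are \(2n\) loop vertices and \(2n+m\) marked ends. Since
\(n-2n+m=2-2g\), we obtain
\[
 \chi(X)=-86n+80n+2(2n+m)=2(m-n)=4-4g.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Proposition~\ref{prop:homotopy}, \(H_2(X;\Z)\cong H_2(\Sigma_g;\Z)\).
The Hopf surface of a circuit is dual to the two-cell attached along that
circuit. Its intersection number with a fixed generator of \(H_2(X;\Z)\) is
therefore \(0\) for a loop and \(\pm1\) for a face, the sign being given by
the direction of \(\mu\). Choose the directions so that both signs occur.
Since \(c_1(X_1)=0\), the class \(-c_1(X)\) is dual to the sum of the Hopf
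surfaces, weighted by the winding numbers in Lemma~\ref{lem:hopf}. We can
thus give \(c_1(X)\) the value \(2k\) on the generator. In particular \(X\)
is spin.

Put \(\pi=\pi_1(\Sigma_g)\), and embed \(\Sigma_g\) in \(X\) so as to
induce an isomorphism on fundamental groups. Its normal bundle is trivial.
Remove disjoint tubular neighbourhoods of two parallel copies. What remains
is a cobordism \(Q\) between two copies of \(\Sigma_g\times S^3\). As
\(\pi_2(X)=0\), both boundary inclusions are \(2\)-connected. By duality,
\(H_*(Q,\partial_-Q;\Z\pi)\) is concentrated in degree three, where it is
stably free of rank \(4-4g-\chi(X)=0\). It vanishes, because \(\Z\pi\) is
stably finite by Kaplansky's theorem. Hence \(Q\) is an \(h\)-cobordism,
and \(H_3(\widetilde X)=0\) by Mayer--Vietoris.

Kreck and L\"uck \cite{KL} proved that a closed spin six-manifold with
fundamental group \(\pi\) and with \(\pi_2=0\) is determined, up to
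orientation-preserving homeomorphism, by the intersection form on the third
homology of its universal cover. So \(X\) is orientation-preservingly
homeomorphic to \(\Sigma_g\times S^4\). Smooth structures on this manifold
are classified up to isotopy by \(H^3(\Sigma_g\times S^4;\Z/2)=0\)
\cite{KS}. The homeomorphism can therefore be replaced by a diffeomorphism.
Composing with a reflection of both factors if necessary, we make it send
our generator to \([\Sigma_g]\). This proves (1).

Almost complex structures inducing a given orientation are, up to homotopy,
sections of a bundle with fibre \(\mathrm{SO}(6)/\mathrm U(3)=\mathbb{CP}^3\).
In degrees at most six, the only nonzero homotopy group of this fibre is
\(\pi_2=\Z\). Two such structures thus differ by a class in
\(H^2(\Sigma_g\times S^4;\Z)\cong\Z\), and their first Chern classes differ
by twice that class. So the homotopy class is determined by \(c_1\), which
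is even because the manifold is spin. Statement (2) now follows from (1),
using a reflection of \(S^4\) for the opposite orientation. \qed

\end{document}
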